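\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\def\zz{\mathbb{Z}}
\def\nn{\mathbb{N}}
\def\cc{\mathfrak{C}}
\def\sS{\mathcal{S}}
\def\ii{^{-1}}
\def\qi{{\rm QI}}

\begin{document}

\title[Quasi-isometries of Thompson's groups]{Quasi-isometries of Thompson's groups: Neretin's group and the failure of rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Thompson's group $V$ is quasi-isometric to Neretin's group of almost automorphisms of the trivalent tree, a simple locally compact group with no lattices. We also show that each of Thompson's groups $F$, $T$ and $V$ is quasi-isometric to its permutational wreath product with any finite group. In particular, none of the three is quasi-isometrically rigid, and the quasi-isometry group of $F$ is uncountable, hence far larger than its automorphism group and its commensurator. The proofs rest on a way of storing one label per node of a binary tree in the shape of the tree itself.
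\end{abstract}

\maketitle

\section*{Introduction}

The algebraic symmetries of Thompson's group $F$ are well understood. Brin \cite{brin} determined its automorphisms, and Burillo and Cleary \cite{bc} represented them by pairs of infinite binary trees in order to study their metric properties. Burillo, Cleary and R\"over \cite{bcr} determined the abstract commensurator of $F$ and showed that it embeds in the quasi-isometry group. These results suggest asking whether $F$ is as rigid geometrically as it is algebraically. Does every quasi-isometry of $F$ come from a commensuration? Is every finitely generated group quasi-isometric to $F$ the same as $F$ up to finite groups? The same questions arise for $T$ and $V$.

We answer both questions negatively for all three groups. Each of them is quasi-isometric to an extension of itself by an infinite locally finite group, in infinitely many essentially different ways. The same argument shows that $V$ is quasi-isometric to Neretin's group of the trivalent tree. That group has no lattices \cite{bcgm}, and as far as we know it was not known to be quasi-isometric to any finitely generated group.

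Every group considered here can be modelled by a space of infinite binary trees whose nodes carry labels from a finite alphabet. For instance, Neretin's group is modelled by trees with unordered children, and $V$ by the same trees with one bit at each node to record the order. We prove that the size of the alphabet is invisible on the large scale. To do this we find, close to every node of every tree, a small rearrangement with a prescribed number of positions, in such a way that these rearrangements do not interfere with one another. They are then used to store the labels.

\section{Background on Thompson's groups and Neretin's group}

Let $\cc=\{0,1\}^{\nn}$ be the Cantor set, with the lexicographic order. For a nonempty finite word $w$, the set $w\cc$ of sequences beginning with $w$ is called a \emph{cone}. Thompson's group $V$ consists of the homeomorphisms of $\cc$ which are locally \emph{prefix replacements} $w\xi\mapsto w'\xi$. The subgroups $F$ and $T$ consist of the elements preserving the order and the associated cyclic order, respectively. All three groups are finitely presented, $F$ is torsion-free, and $T$ and $V$ are simple. See Cannon, Floyd and Parry \cite{cfp}.

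Let $G$ be one of these groups, and let $D$ be the set of eventually zero sequences, with $0^\infty$ removed if $G=F$. Then $G$ acts transitively on $D$, so for a finite group $A$ the permutational wreath product
$$
A\wr_D G=\Big(\bigoplus_D A\Big)\rtimes G
$$
is finitely generated.

Let $W$ be the compact group of automorphisms of the rooted binary tree, acting on $\cc$. For a subgroup $K$ of $W$, write $K^+=(K\times K)\rtimes \zz/2$ for the group which acts by $K$ on each of $0\cc$ and $1\cc$ and may exchange them. We call $K$ \emph{admissible} if it is closed and is a subgroup of finite index in $K^+$. In that case the homeomorphisms of $\cc$ which are locally of the form
\begin{equation}\label{local}
w\xi\longmapsto w'k(\xi),\qquad k\in K,
\end{equation}
form a group $V_K$. It is a locally compact group in which $K^+$ is compact and open. It is generated by $V$ and $K^+$, so it is compactly generated, and we give it a word metric. Groups of this kind are studied by Le Boudec \cite{leboudec}. There are three main examples:
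\begin{enumerate}
\item For $K=1$ we obtain $V$.
\item For $K=W$ we obtain \emph{Neretin's group} $N$ \cite{neretin}, which is isomorphic to the group of almost automorphisms of the trivalent tree.
\item For $K$ the closure of the first Grigorchuk group we obtain the completion of R\"over's group considered by Barnea, Ershov and Weigel \cite{bew}.
\end{enumerate}
The group $N$ is simple \cite{kapoudjian}. The inclusion of $V$ in $N$ is far from being a quasi-isometry, since infinitely many elements of $V$ lie in the compact group $W$. The usual source of quasi-isometries with discrete groups is also unavailable:

\begin{thm}(Bader, Caprace, Gelander and Mozes \cite{bcgm}) The group $N$ contains no lattice.
\end{thm}

Two groups are \emph{virtually isomorphic} if they are related by a finite chain of homomorphisms, in either direction, with finite kernel and image of finite index. A finitely generated group is \emph{quasi-isometrically rigid} if every finitely generated group quasi-isometric to it is virtually isomorphic to it. We write $\qi(G)$ for the group of quasi-isometries of $G$, modulo those at finite distance from the identity.

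In what follows we set up spaces of labelled trees, identify the groups above with such spaces, and then compare the spaces for different alphabets.

\section{Binary trees}

We work in two settings at once. In the \emph{symmetric} setting, a \emph{piece} is any nonempty proper clopen subset of $\cc$. In the \emph{planar} setting, a piece is a nonempty proper clopen subset which is an arc for the cyclic order. Such an arc has a linear order of its own. Cones are pieces in both settings.

\begin{defn} A \emph{tree} is an infinite rooted tree whose nodes are pieces, each node having two unordered children, such that
\begin{enumerate}
\item every node is the disjoint union of its children,
\item all but finitely many nodes are cones $w\cc$ with children $w0\cc$ and $w1\cc$.
\end{enumerate}
Given a finite alphabet with a distinguished letter $0$, a \emph{labelled tree} is a tree with a letter at each node, all but finitely many of these letters being $0$.
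\end{defn}

Unlabelled trees correspond to the alphabet $\{0\}$. By a \emph{subtree} we always mean a node with all its descendants and their labels. The subtrees at the two children of the root of $u$ are the \emph{halves} of $u$, written $u_0,u_1$ in either order. A subtree is \emph{standard} if all its nodes are as in (2) and have label $0$. All but finitely many subtrees of a labelled tree are standard, and every sufficiently small cone inside the root occurs as the root of a standard subtree.

A \emph{forest} is a finite set of labelled trees with disjoint roots. If the roots of two forests $r,r'$ have the same union, we define
$$
\delta(r,r')=\text{the number of subtrees occurring in exactly one of $r,r'$}.
$$
This is finite, and it is a metric. It is a version of the metric on Farley's cube complexes \cite{farley}. To \emph{split} a tree in a forest is to replace it by its halves, which removes exactly one subtree. The reverse operation is a \emph{merge}. By splitting from the top down, both $r$ and $r'$ can be turned into the forest of their maximal common subtrees, using $\delta(r,r')$ splits in total. In particular, balls for $\delta$ are finite.

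All our maps will be controlled in the following way.

\begin{defn} Let $\sS$ be a set of labelled trees which is closed under taking halves. Let $\Psi$ send each $u\in\sS$ to a labelled tree with the same root, possibly over another alphabet. We call $\Psi$ \emph{local} if there is a constant $B$ such that
$$
\delta\big(\Psi(u),\{\Psi(u_0),\Psi(u_1)\}\big)\le B\qquad\text{for all }u\in\sS.
$$
\end{defn}

\begin{lem}\label{lipschitz} A local map, applied to each tree of a forest, satisfies $\delta(\Psi(r),\Psi(r'))\le B\,\delta(r,r')$.
\end{lem}

\begin{proof} Split $r$ and $r'$ down to a common forest as above. Every tree encountered lies in $\sS$, and each split changes the image by at most $B$.
\end{proof}

Finally, fix an alphabet with $q$ letters and consider the forests consisting of exactly two trees whose roots cover $\cc$. With the metric $\delta$, they form a space which we call $X^V_q$ in the symmetric setting and $X^T_q$ in the planar setting. Let $X^F_q\subset X^T_q$ be the subspace where both roots are intervals for the lexicographic order.

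\section{Some groups acting on labelled trees}

Labelled trees arise from the following data. Suppose we have a set of objects called \emph{charts}. Each chart has a piece as its \emph{image}, and has an unordered pair of \emph{halves}, which are charts whose images partition its image. Suppose also that
\begin{enumerate}
\item each cone $w\cc$ is the image of a distinguished \emph{standard} chart, whose halves are the standard charts of $w0\cc$ and $w1\cc$,
\item all but finitely many iterated halves of any chart are standard,
\item two charts with disjoint images whose union is a piece are the halves of exactly $q$ charts.
\end{enumerate}
For each pair in (3), name the $q$ charts by the $q$ letters, giving the letter $0$ to the standard chart if it is among them. The images and names of the iterated halves of a chart then form a labelled tree. Conversely, a labelled tree comes from exactly one chart: this is forced at all sufficiently deep nodes by (1) and (2), and we work upward using (3). So charts are the same as labelled trees.

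\begin{prop}\label{models} Each of the following groups acts transitively by isometries on the given space, with compact open stabilizers:
\begin{enumerate}
\item the group $V_K$ on $X^V_q$, where $q=[K^+:K]$,
\item the discrete group $A\wr_D G$ on $X^G_q$, where $q=|A|$ for $G=F,T$ and $q=2|A|$ for $G=V$.
\end{enumerate}
\end{prop}

\begin{proof} For (1), consider homeomorphisms $u$ from $\cc$ onto a piece which are locally of the form \eqref{local}. A chart is a class $uK$ of such maps. Its halves are the classes of $\xi\mapsto u(0\xi)$ and $\xi\mapsto u(1\xi)$, and the standard chart of $w\cc$ is the class of $\xi\mapsto w\xi$. Two maps give the same unordered pair of halves exactly when they differ by composition on the right with an element of $K^+$. Since $K\le K^+$, halves are well defined, and the three conditions hold with $q=[K^+:K]$.

The group $V_K$ acts on charts by composition on the left. This commutes with taking halves, so it preserves $\delta$. The points of $X^V_q$ are precisely the pairs of halves of elements of $V_K$, so $X^V_q=V_K/K^+$.

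For (2), a chart is a pair $(u,f)$. Here $u$ is a homeomorphism from $\cc$ onto a piece which is locally a prefix replacement, and which is increasing in the planar setting. The second entry is a finitely supported function
$$
f:\big(D\cap u(\cc)\big)\setminus\{u(0^\infty)\}\longrightarrow A.
$$
Halves are defined as before, restricting $f$, and standard charts have $f$ trivial. To recover a chart from its halves we must supply the value $f(u(10^\infty))$, and in the symmetric setting we must also say which half comes first. This gives the stated values of $q$.

An element $(f_1,g)$ of the wreath product sends $(u,f)$ to the chart formed by $gu$ and the appropriate restriction of $f_1\cdot(f\circ g\ii)$. This again commutes with taking halves. The two maps in a point of $X^G_q$ are the halves of an element of $G$, so the action is transitive. The stabilizer of the pair of standard charts of $0\cc$ and $1\cc$ has order at most $2|A|^2$.
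\end{proof}

Let $\Gamma$ be one of these groups and $x$ a point of its space. Since balls are finite, a set of elements $\gamma$ on which $\delta(x,\gamma x)$ is bounded lies in finitely many cosets of the stabilizer, and so has bounded word length. Conversely, $\delta(x,\gamma x)$ is at most a constant times the word length of $\gamma$. Thus the orbit map is a coarse equivalence. A coarse equivalence between word metrics is a quasi-isometry, as one sees by applying it and its coarse inverse along shortest words. Hence we have:

\begin{prop}\label{transfer} If two of the spaces in Proposition \ref{models} are quasi-isometric, then so are the corresponding groups.
\end{prop}

\section{Groups quasi-isometric to $F$, $T$ and $V$}

We can now state the main result.

\begin{thm}\label{main}
\begin{enumerate}
\item Thompson's group $V$ is quasi-isometric to Neretin's group $N$, and more generally to $V_K$ for every admissible $K$.
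\item If $G$ is $F$, $T$ or $V$, and $A$ is any finite group, then $G$ is quasi-isometric to $A\wr_D G$.
\end{enumerate}
\end{thm}

The closest earlier result to (1) is due to Le Boudec \cite{leboudec}, who used the subgroup $V$ to prove that $N$ is compactly presented, with Dehn function bounded above by that of $V$. By quasi-isometry invariance, Theorem \ref{main} shows that the two Dehn functions are equivalent.

Part (2) belongs to a line of work on the flexibility of wreath products. Dyubina \cite{dyubina} observed that a lamp group can be replaced by a bi-Lipschitz equivalent one. Genevois and Tessera \cite{gt}, building on Whyte \cite{whyte}, showed that ordinary wreath products of finite groups with a nonamenable group are quasi-isometric when the orders of the lamp groups have the same prime divisors. Le Boudec \cite{lb2} found simple groups quasi-isometric to wreath products, by exhibiting both as cocompact lattices in one group. In Theorem \ref{main} the lamps disappear altogether while the base group stays the same, and there is no condition on primes.

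\begin{cor} None of $F$, $T$ and $V$ is quasi-isometrically rigid. Each is quasi-isometric to infinitely many finitely presented groups, no two of which are virtually isomorphic.
\end{cor}

\begin{proof} For $p$ prime, the groups $(\zz/p)\wr_D G$ are quasi-isometric to $G$, hence finitely presented. Virtually isomorphic groups have virtually isomorphic maximal locally finite normal subgroups. This subgroup is trivial for $G$, so for $(\zz/p)\wr_D G$ it is the infinite $p$-group $\bigoplus_D\zz/p$.
\end{proof}

\begin{cor} If $G$ is $F$, $T$ or $V$, then $\qi(G)$ contains the unrestricted product $P^{\nn}$ for every finite group $P$. In particular, the image of the abstract commensurator of $G$ has uncountable index in $\qi(G)$.
\end{cor}

\begin{proof} Choose a finite group $A$ with a faithful action of $P$ on the set $A\setminus\{1\}$, and let $P$ fix $1$. Generate $A\wr_D G$ by generators of $G$ together with the whole copy of $A$ at one point of $D$. Then $P^D$ acts on the Cayley graph by automorphisms, sending $(f,g)$ to $(\pi\cdot f,g)$ with $\pi\in P^D$ acting coordinatewise.

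If $\pi\ne1$, it moves some $f$ supported at a single point $x$. The element $(f,g)\ii(\pi\cdot f,g)$ is then a nontrivial lamp at $g\ii(x)$. It takes infinitely many values as $g$ varies, so $\pi$ is not at finite distance from the identity. Thus $P^D$ embeds in $\qi(A\wr_D G)\cong\qi(G)$. The abstract commensurator of a finitely generated group is countable.
\end{proof}

By Propositions \ref{models} and \ref{transfer}, Theorem \ref{main} follows from the next statement, whose proof occupies the two remaining sections.

\begin{thm}\label{absorb} For $G=F,T,V$ and every $q\ge2$, the spaces $X^G_q$ and $X^G_1$ are quasi-isometric.
\end{thm}

The last step of the proof uses the fact that a node has exactly two children, and we make no claim about Neretin's groups of trees of higher valence.

\section{Open and closed shapes}

A \emph{shape} with $s$ leaves is a finite rooted binary tree, with unordered children, whose leaves are numbered $1,\dots,s$. In the planar setting we require the leaves below each node to be consecutive, so that we may speak of left and right halves. We regard a subtree as a shape by renumbering its leaves in increasing order, and we write $u\wedge v$ for a shape with halves $u$ and $v$.

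For shapes with the same number of leaves, $\delta$ is defined as before, comparing subtrees with their original numbering. A ball of given radius has size bounded independently of $s$, and the depths of a given leaf in two shapes differ by at most their distance. A set of shapes is \emph{$c$-connected} if any two of its members are joined by a chain in the set with steps of length at most $c$.

The purpose of this section is to prove the following.

\begin{prop}\label{shapes} For each $q\ge2$ there are a constant $C$ and a family of shapes, called \emph{open}, with the following properties. Call a shape \emph{closed} if it is not open but both its halves are open.
\begin{enumerate}
\item The shape with one leaf is open, and the halves of an open shape are open.
\item Every open shape has a leaf at depth at most $C$.
\item The closed shapes with a given number of leaves can be partitioned into classes, each having exactly $q$ members and diameter at most $C$.
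\end{enumerate}
\end{prop}

The difficulty is that the number of available shapes need not be divisible by $q$. We will leave a large family of shapes open, large enough that all the remainders can be collected in one place. These are the \emph{thin} shapes, defined as follows.

In the symmetric setting, the thin shapes are the combs
$$
[a_1,\dots,a_s]=(\cdots((a_1\wedge a_2)\wedge a_3)\cdots)\wedge a_s,
$$
where $a_1,\dots,a_s$ is any ordering of the leaves. In the planar setting they are defined recursively as the shapes
$$
\langle u,k,v\rangle=(u\wedge k)\wedge v,
$$
where $k$ is a leaf and $u,v$ are thin shapes on the leaves before and after $k$. Either of $u,v$ may be empty, and is then omitted. So every binary search tree with keys $1,\dots,s$ gives a thin planar shape, and all of them arise in this way.

In both settings there are thin shapes of every size, the halves of a thin shape are thin, and a thin shape has a leaf at depth at most $2$. Let $M_s$ be the set of shapes with $s$ leaves both of whose halves are thin.

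\begin{lem}\label{thin} There is a constant $c$ such that, for all $s\ge5$, the set $M_s$ is $c$-connected and each thin member of $M_s$ is within distance $c$ of a member which is not thin.
\end{lem}

\begin{proof} In the symmetric setting, the members of $M_s$ are the shapes
\begin{equation}\label{combs}
[a_1,\dots,a_k]\wedge[a_s,a_{s-1},\dots,a_{k+1}],\qquad 1\le k<s.
\end{equation}
Changing $k$ by one moves this shape by at most $4$, and exchanging $a_k$ with $a_{k+1}$ moves it by at most $6$. Adjacent transpositions generate the symmetric group, so $M_s$ is $6$-connected. A thin shape can be written with $k=s-1$, and changing to $k=s-2$ gives a shape which is not thin.

In the planar setting, a rotation of a search tree at its root, or at the right child of its root, moves the associated thin shape by a bounded amount. Indeed, a bounded number of splits takes both shapes to the same keys and the same thin subtrees. These two rotations and their inverses connect all search trees with given keys (compare Cleary \cite{cleary}). To see this, first rotate at the root until the smallest key is there. Then rotate at the right child until it has no left child, so that it holds the next key, and rotate that key to the root. Repeating the last two steps produces the search tree with no right children.

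We can therefore move any member of $M_s$, by bounded steps within $M_s$, until its left half is a left comb and its right half is a right comb. It then has the form \eqref{combs} with $a_i=i$, and these shapes are connected by changing $k$.

Now take a thin planar shape, and choose five keys $k_1<\dots<k_5$ forming a connected part of its search tree which contains the root. At most ten splits turn the shape into a list $u_0,k_1,u_1,\dots,k_5,u_5$, where each $u_i$ is thin or empty. Put
$$
u=\langle u_0,k_1,\langle u_1,k_2,\langle u_2,k_3,u_3\rangle\rangle\rangle,\qquad
v=\langle\emptyset,k_4,\langle u_4,k_5,u_5\rangle\rangle.
$$
Then $u\wedge v$ lies in $M_s$, within distance $20$ of the original shape. In a thin shape with more than one leaf, there is a leaf among the two halves and the right half of the left half. But $u$, $v$ and the right half of $u$ each have at least two leaves, so $u\wedge v$ is not thin.
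\end{proof}

\begin{proof}[Proof of Proposition \ref{shapes}] Let $Y_s$ be the set of members of $M_s$ which are not thin. By Lemma \ref{thin}, for $s\ge5$ every member of $M_s$ is within $c$ of $Y_s$, and $Y_s$ is $3c$-connected. Since $|M_s|\ge\lfloor s/2\rfloor$ and balls of radius $c$ have bounded size, we can choose $s_0\ge5$ such that $|Y_s|\ge q$ for all $s\ge s_0$. For such $s$, start with a member of $Y_s$ within $c$ of a thin shape, and add members one at a time using $3c$-connectedness. This gives $q$ members of $Y_s$ within distance $3cq$ of that thin shape, which we call \emph{spare}.

We define the open shapes by induction on $s$. All shapes with fewer than $s_0$ leaves are open, and so are all thin shapes. For $s\ge s_0$, let $Z_s$ be the set of shapes with $s$ leaves which are not thin and whose halves are open. It contains $Y_s$. Let $j\in\{0,\dots,q-1\}$ be the remainder of $|Z_s|$ modulo $q$, and declare $j$ of the spare shapes to be open. No other shapes are open. The closed shapes with $s$ leaves are the remaining members of $Z_s$, so their number is divisible by $q$.

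Property (1) is immediate. There is a constant $c_1$ such that every open shape is within $c_1$ of a thin shape, and so has a leaf at depth at most $c_1+2$. This gives (2).

For (3), replace the halves of a member of $Z_s$ by nearby thin shapes. This shows that it is within $2c_1+2$ of $M_s$, and so within $2c_1+2+c$ of $Y_s$. Therefore $Z_s$ is $c_2$-connected, for a constant $c_2$ independent of $s$.

The vertices of any finite connected graph can be listed so that consecutive ones are at distance at most $3$ (Sekanina \cite{sekanina}). For instance, traverse a spanning tree depth first, recording vertices of even depth on first arrival and those of odd depth on last departure. So $Z_s$ can be listed with consecutive members at distance at most $3c_2$. After deleting the $j$ open members, consecutive distances are at most $3qc_2$. Cutting the list into blocks of length $q$ gives classes of diameter at most $3q^2c_2$.
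\end{proof}

\section{Absorbing the labels}

Fix an alphabet $\Sigma$ with $q$ letters, and fix open shapes, classes and a constant $C$ as in Proposition \ref{shapes}.

Whenever a tree is cut along finitely many nodes which partition its root, the part above the cut gives a shape. We number its leaves by the order of their least points in the symmetric setting, and by their order along the root arc in the planar setting. Cutting a standard tree at depth $i$ gives a shape $S_i$ which does not depend on the cone. By Proposition \ref{shapes}(2) there is a least $e\ge1$ for which $S_e$ is not open, and this shape is closed. We give the $q$ members of each class the $q$ letters of $\Sigma$ as \emph{values}, in such a way that $S_e$ has value $0$.

The construction has three steps.

\medskip

\noindent{\bf (1) Marking the nodes.} We mark some nodes of every tree, and attach an open shape $P(u)$ to every tree $u$, according to the following rule. Labels play no part in it.
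\begin{quote}
Let $P^+(u)=P(u_0)\wedge P(u_1)$. If this shape is open, the root of $u$ is unmarked and $P(u)=P^+(u)$. If it is closed, the root of $u$ is marked and $P(u)$ is the single leaf given by that root.
\end{quote}
Thus $P(u)$ is obtained by cutting $u$ at its highest marked nodes, and $P^+(u)$ by cutting at the highest marked nodes other than the root.

In standard trees we mark the cones $w\cc$ for which the length of $w$ is divisible by $e$. This obeys the rule, by the choice of $e$. The rule then defines the marking of every other tree, by induction on the number of nonstandard subtrees. So the rule holds at every node, and whether a node is marked depends only on the subtree at that node. By Proposition \ref{shapes}(2), every node is marked or has a marked descendant at most $C$ levels below it.

The \emph{value} of a marked node is the value of its closed shape $P^+$. All but finitely many marked nodes of a tree have value $0$. To \emph{switch} at a marked node is to replace its closed shape by another member of the same class, keeping the subtrees at the leaves.

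The essential point is that switching does not disturb the marking. The subtrees at the leaves are untouched, so their roots remain marked. All proper subtrees of the new closed shape are open, so applying the rule upward leaves its intermediate nodes unmarked and marks its root. Since $P$ is a single leaf at that node both before and after, the rule gives the same results as before at all its ancestors. Hence a switch preserves the set of marked nodes, as subsets of $\cc$, and it changes the closed shape at only one of them. Switches at different nodes commute.

We also need to switch labelled trees. For each closed shape $S$, let $S'$ be the member of its class with value $0$. The two shapes have the same number of internal nodes. Fix a bijection between these which matches the roots and matches the nodes at which $S$ and $S'$ have a common subtree. When switching between $S$ and $S'$, we carry the labels along this bijection. Common subtrees then keep their labels, so such a switch moves a labelled tree by at most $C$.

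\medskip

\noindent{\bf (2) Turning values into labels.} Call a tree \emph{flat} if all its marked nodes have value $0$. We consider two sets of flat trees carrying letters of $\Sigma$, all but finitely many equal to $0$:
\begin{itemize}
\item in $\sS_1$, each marked node carries one letter and each unmarked node carries none;
\item in $\sS_2$, each marked node carries an ordered pair of letters and each unmarked node carries one.
\end{itemize}
Filling the unused places with $0$, we regard these as sets of labelled trees over $\Sigma$ and $\Sigma\times\Sigma$. Both sets are closed under taking halves.

Given an unlabelled tree $u$, switch every marked node to value $0$ and write its old value on it. Only finitely many switches are needed, and the result is an element $R_1(u)$ of $\sS_1$. The same procedure applied to a $\Sigma$-labelled tree gives an element $R_2(u)$ of $\sS_2$. By step (1), these maps are bijections
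$$
R_1:\{\text{trees}\}\longrightarrow\sS_1,\qquad
R_2:\{\Sigma\text{-labelled trees}\}\longrightarrow\sS_2.
$$
Their inverses switch each marked node back to the recorded value.

The tree $R_i(u)$ is obtained by merging $R_i(u_0)$ with $R_i(u_1)$, making at most one switch at the root, and adjusting the label of the root. The same is true of $R_i\ii$. Hence all four maps are local, with constant $C+3$.

\medskip

\noindent{\bf (3) Moving the labels down.} It remains to compare $\sS_2$ with $\sS_1$. We use the branching of the tree to make room, in the spirit of \cite{whyte} and \cite{gt}, by a rule which is compatible with taking halves.

Order the two children of each node as we ordered the leaves of shapes. At each unmarked node choose a \emph{preferred} child, namely the one whose subtree has a marked node at the smaller depth, taking the first child in case of a tie. Starting at any node $z$ and following preferred children, we reach a marked node $m(z)$ in at most $C$ steps. If $z$ is marked, then $m(z)=z$.

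Call a node \emph{initial} if it is not a preferred child. The initial nodes are the root, both children of each marked node, and one child of each unmarked node. The map $m$ is a bijection from the initial nodes to the marked nodes. Its inverse goes upward from a marked node until it first meets an initial node, which may be the marked node itself.

In a tree $y\in\sS_2$, each node carries exactly as many letters as it has initial children. Pass these letters to those children, in order, and give the root an additional letter $a\in\Sigma$. Every initial node $z$ has now received exactly one letter, which we move to $m(z)$. The result is an element $H_a(y)$ of $\sS_1$, and the map
$$
\sS_2\times\Sigma\longrightarrow\sS_1,\qquad (y,a)\longmapsto H_a(y)
$$
is a bijection. Define $L:\sS_1\to\sS_2$ by $L(H_a(y))=y$.

The trees $H_a(y)$ and $H_0(y)$ differ in at most one label, at depth at most $C$, so
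\begin{equation}\label{oneletter}
\delta(H_a(y),H_0(y))\le 2C+2.
\end{equation}
The choices made at a node depend only on the subtree at that node, and exactly one letter travels down each edge of the tree. Consequently the halves of $H_a(y)$ are $H_{a_0}(y_0)$ and $H_{a_1}(y_1)$, for some letters $a_0,a_1$. This shows that $L$ commutes with taking halves, so it is local. Together with \eqref{oneletter}, it also shows that $H_0$ is local, with constant $4C+5$.

\medskip

We now put the three steps together, and define
$$
E=R_1\ii\circ H_0\circ R_2,\qquad E'=R_2\ii\circ L\circ R_1.
$$
The map $E$ sends $\Sigma$-labelled trees to unlabelled trees, and $E'$ goes the other way. Both preserve roots, so applying them to the two trees of a forest gives maps
$$
E:X^G_q\longrightarrow X^G_1,\qquad E':X^G_1\longrightarrow X^G_q
$$
for each of $G=F,T,V$. By Lemma \ref{lipschitz}, applied to each factor, both are Lipschitz. We have $E'\circ E=\mathrm{id}$. If $u$ is an unlabelled tree and $R_1(u)=H_a(y)$, then $E(E'(u))=R_1\ii(H_0(y))$, so Lemma \ref{lipschitz} and \eqref{oneletter} give
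$$
\delta\big(E(E'(u)),u\big)\le (C+3)(2C+2).
$$
Therefore $E$ is a quasi-isometry with coarse inverse $E'$. This proves Theorem \ref{absorb}, and with it Theorem \ref{main}.

\end{document}
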